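# Bounding the Mordell–Weil rank of an abelian fibered variety by its dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** Oguiso's Shioda–Tate formula bounds the Mordell–Weil rank of an abelian fibered variety $X\to Y$ by $\rho(X)-2$. We prove bounds that do not involve $\rho(X)$. If $X$ is klt with $-K_X$ nef, or is rationally connected, the rank is at most $g(10\dim Y+8)$, where $g$ is the fibre dimension. In particular, an elliptic Calabi–Yau $n$-fold has Mordell–Weil rank at most $10n-2$, for every $n$ and every base. The proof rests on two new results. The conductor of an abelian variety over a complex curve is at most $4\pi$ times its height. Bend-and-break can be carried out with control of the conductor of a local system.

## 1. Introduction

We work over $\mathbf C$. An *abelian fibered variety* is a surjective morphism $\varphi:X\to Y$ of normal projective varieties, with a rational section, whose generic fibre $A$ is an abelian variety over $K=\mathbf C(Y)$. Put $g=\dim A\ge1$ and $m=\dim Y\ge1$. Let $\operatorname{Tr}A$ be the $K/\mathbf C$-trace, and put
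$$g_0=\dim\operatorname{Tr}A,\qquad r=r(A)=\operatorname{rank}\bigl(A(K)/\operatorname{Tr}A(\mathbf C)\bigr).$$
When $\mathrm{MW}(\varphi)=A(K)$ is finitely generated, $r$ is its rank. "Simple" always means simple over the function field.

### Known results

Under mild hypotheses, Oguiso [Og1, Theorem 1.1] proved that $\mathrm{MW}(\varphi)$ is finitely generated and that
$$r=\rho(X)-\rho(Y)-\operatorname{rank}\mathrm{NS}(A)-\sum_i(m_i-1)\le\rho(X)-2. \tag{1}$$
Here $m_i$ is the number of prime divisors over the $i$-th component of the discriminant. See also Hindry–Pacheco–Wazir [HPW], and Kahn [Ka], whose version of the identity needs no hypotheses. None of these formulas bounds $r$ until $\rho(X)$ is known. The best a priori bounds I know of are the following.

* **Elliptic fibrations.** For elliptic K3 surfaces $r\le18$, which is sharp. Grassi, Miranda, Paranjape, Srinivas and Weigand [GMPSW] prove $r\le28$ for elliptic Calabi–Yau threefolds, and $r\le38$ for fourfolds under additional assumptions. In higher dimension their bound depends on the degree of a suitable curve in the smooth locus of $Y$. They conjecture a bound linear in $\dim X$.
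* **Abelian fibrations.** The boundedness theorems of [EFGMS] give ineffective bounds for certain classes of $K$-trivial varieties. For hyperkähler manifolds fibered over $\mathbf P^m$ with $m\ge5$, the estimate $b_2\le8m+13$ of Fu–Wang–Zheng [FWZ] gives $r\le8m+9$ (compare [Og2]).
* **Conductor and height.** Over a curve, Hindry–Pacheco [HP] bound the conductor by an inexplicit multiple of the height. Gao–Gu [GG, §8] obtain explicit estimates in the semistable case from a formula of de Jong–Shokrieh [dJS]. Comparing Voronoi cells with balls in that formula gives the constant $2\pi e\approx17.08$. The constant $12$ is known for Jacobians, by Noether's formula, and for rank-one degenerations [SB, FWZ].

### New results

**Theorem 1.** *Let $X\to Y$ be an abelian fibered variety. Suppose that $X$ is birational to a projective klt variety with nef anticanonical class, or that $X$ is rationally connected. Then*
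$$r\le g\,(10m+8).$$
*If $A$ has no elliptic isogeny factor over $K$, then $r<(2\pi-1)\,g\,(m+1)$.*

Nothing is assumed about $Y$, the singular fibres or the polarization. For $g=1$ the bound is $10\dim X-2$. This is a linear bound as conjectured in [GMPSW], valid for $K$-trivial klt varieties of every dimension. It also removes the additional assumptions from their bound $38$.

The order of growth $gm$ is optimal. If $E$ is an elliptic curve with complex multiplication, the fibration $(E^g\times E^m)/\pm1\to E^m/\pm1$ has a klt, numerically $K$-trivial total space, and $r=\operatorname{rank}\operatorname{Hom}(E^m,E^g)=2gm$.

The next theorem applies to all abelian fibered varieties. For an abelian variety over the function field of a smooth projective curve $C$, we use the following notation.

* $\mathcal L$ is the Lie algebra bundle of the Néron model, and $h=-\deg\mathcal L$ is the *height*.
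* $\Lambda$ is the local system of first integral homology groups, with local monodromy $T_v$ at $v\in C$.
* $f_v=\operatorname{rank}(T_v-1)$, and $f=\sum_v f_v$ is the *conductor*.
* $\Phi_v=\operatorname{coker}(T_v-1)_{\rm tors}$ is the component group of the Néron model at $v$.

Sums involving $1/f_v$ run over the points with $f_v>0$.

**Theorem 2.** *Let $X\to Y$ be any abelian fibered variety. Let $\Gamma\subset Y$ be a very general complete intersection curve of very ample divisors, of genus $q$. Let $h,f_v,\Phi_v$ be the invariants of the restriction $A_\Gamma$.*

*(a) One has*
$$r+\sum_v f_v\bigl(|\Phi_v|^{1/f_v}-1\bigr)\le(4\pi-2)h+2g(q-1)+2g_0 .$$

*(b) If $K_Y\cdot\Gamma<0$, $A$ is simple and $X$ is not uniruled, then*
$$r<(4\pi-2)(m+1)\,\frac{h}{-K_Y\cdot\Gamma}.$$

Part (a) extends to all dimensions the classical inequality $r+\sum(m_v-1)\le10h+2q-2$ for nonconstant semistable elliptic surfaces, with $10$ replaced by $4\pi-2<10.57$.

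**Corollary 3.** *Let $X$ be smooth. If $-K_X$ is nef and $Y=\mathbf P^m$, then $r\le(4\pi-2)(m+1)-2(g-g_0)$. If $K_X\equiv0$ and $A$ is simple, then $r<(4\pi-2)(m+1)$ for any base $Y$.*

These results come from the following two theorems.

**Theorem 4.** *Every abelian variety over the function field of a smooth projective complex curve satisfies*
$$f\le\sum_v f_v\,|\Phi_v|^{1/f_v}\le4\pi h .$$

For semistable elliptic curves the middle term equals $12h$. So $4\pi\approx12.57$ is within $5\%$ of the best constant, uniformly in the dimension, polarization and reduction type.

**Theorem 5.** *Let $Z$ be a smooth projective variety of dimension $m$, and let $D=\sum D_i$ be a simple normal crossing divisor. Let $\Lambda$ be a local system of free $\mathbf Z$-modules of finite rank on $U=Z\setminus D$, with monodromy $T_i$ around $D_i$. Put $f_i=\operatorname{rank}(T_i-1)$ and $\mathfrak f=\sum f_iD_i$.*

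*Let $\gamma:\Gamma\to Z$ be a map from a smooth projective curve with $\gamma(\Gamma)\not\subset D$ and $K_Z\cdot\gamma<0$. Then through all but finitely many points of $\gamma(\Gamma)\cap U$ there passes a nonconstant $\nu:\mathbf P^1\to Z$ with*
$$\sum_{y\in\mathbf A^1}f_y(\nu^*\Lambda)\le(m+1)\,\frac{\mathfrak f\cdot\gamma}{-K_Z\cdot\gamma}.$$

The divisor $\mathfrak f$ need not be nef, so the Miyaoka–Mori theorem [MM] does not apply to it. Theorem 5 is what allows us to ignore the singularities of the base.

I do not claim that $10m+8$ is attained for $m\ge2$, or that $4\pi$ is optimal. In the hyperkähler case, Corollary 3 is slightly weaker than [FWZ].

## 2. A functional on Euclidean lattices

Theorem 4 is proved by changing the Hodge metric so that its curvature concentrates at the bad points. This is in the spirit of volume estimates near cusps, as in [BT]. Neighbourhoods of different cusps of Siegel space overlap, and the functional below deals with this. Lemma 7 uses the idea behind the Stuhler–Grayson filtration [Gr].

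Fix $0<\kappa<1$. Let $L$ be a free $\mathbf Z$-module of rank $n$, and let $S$ be a positive definite form on $L_{\mathbf R}$. For a sublattice $W$, write $\det_SW$ for its Gram determinant, with $\det_S0=1$.

If $L_0\subset L$ is primitive, $L/L_0$ carries the quotient form. Let $\overline W$ be the image of $W$ in $L/L_0$. Since orthogonal projection does not increase volumes,
$$\det\nolimits_SW\ge\det\nolimits_S(W\cap L_0)\cdot\det\nolimits_S\overline W. \tag{2}$$

Let $\mathcal K(L)$ be the set of positive definite $S$ such that $\det_SW\ge\kappa^{\operatorname{rank}W}$ for all sublattices $W$. It contains every integral positive definite form. For positive definite $G$, put
$$\delta(S,G)=\operatorname{tr}(G^{-1}S)-\log\det(G^{-1}S)-n,\qquad \mathcal E(L,G)=\inf_{S\in\mathcal K(L)}\delta(S,G).$$
If $x_i$ are the eigenvalues of $G^{-1}S$, then $\delta=\sum(x_i-\log x_i-1)\ge0$.

**Lemma 6.** *Let $L_0\subset L$ be primitive.*

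1. *$\mathcal E(L_0,G)\le\mathcal E(L,G)$.*
2. *Equality holds if the quotient of $G$ lies in $\mathcal K(L/L_0)$.*
3. *If $x\ge1$ and $\det_GL\le(\kappa/x)^n$, then $\mathcal E(L,G)\ge n(x-\log x-1)$.*

*Proof.* Decompose $L_{\mathbf R}$ into $L_{0,\mathbf R}$ and its $G$-orthogonal complement, so that $G=G_0\oplus G_1$.

For the first assertion, let $S\in\mathcal K(L)$ have diagonal blocks $S_0,S_1$. Then $S_0\in\mathcal K(L_0)$ and $\det S\le\det S_0\det S_1$. Hence $\delta(S,G)\ge\delta(S_0,G_0)+\delta(S_1,G_1)\ge\delta(S_0,G_0)$.

For the second, let $S_0\in\mathcal K(L_0)$ and put $S=S_0\oplus G_1$. Then $S\in\mathcal K(L)$ by (2), and $\delta(S,G)=\delta(S_0,G_0)$.

For the third, let $S\in\mathcal K(L)$. The geometric mean $x'$ of the $x_i$ is at least $x$. By the inequality of arithmetic and geometric means, $\delta\ge n(x'-\log x'-1)$. This expression increases for $x'\ge1$. ∎

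**Lemma 7.** *Let $\Lambda$ be the first homology of a principally polarized abelian variety, with Hodge metric $G$. There is a primitive Lagrangian sublattice $W_0$ such that $\mathcal E(\Lambda,G')=\mathcal E(W_0,G')$ for all forms $G'\ge\kappa G$.*

*Proof.* The symplectic form identifies $\Lambda$ isometrically with its dual, so $\det_G\Lambda=1$. For primitive $W$ with symplectic complement $W^\perp$, it identifies $\Lambda/W^\perp$ isometrically with the dual of $W$. Hence $\det_GW^\perp=\det_GW$.

Only finitely many sublattices have determinant at most $1$. Choose $W$ with $\det_GW$ minimal, and of least rank among such. It is primitive. By (2),
$$\det\nolimits_G(W\cap W^\perp)\,\det\nolimits_G(W+W^\perp)\le\det\nolimits_GW\,\det\nolimits_GW^\perp=(\det\nolimits_GW)^2 .$$
So $W\cap W^\perp$ is also a minimizer, and therefore $W\subset W^\perp$. Choose a primitive Lagrangian $W_0\supset W$.

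By minimality, every sublattice of $\Lambda/W$ has $G$-determinant at least $1$. So for $G'\ge\kappa G$, the quotient of $G'$ lies in $\mathcal K(\Lambda/W)$. Lemma 6 gives
$$\mathcal E(\Lambda,G')=\mathcal E(W,G')\le\mathcal E(W_0,G')\le\mathcal E(\Lambda,G').\qquad∎$$

## 3. Proof of Theorem 4

By Zarhin's trick, $(A\times A^\vee)^4$ has a principal polarization. Passing to it multiplies $h$ by $8$, because $h$ is an isogeny invariant in characteristic zero. It multiplies $f_v$ by $8$ and raises $|\Phi_v|$ to the eighth power, because a matrix and its transpose have the same elementary divisors. So we may assume that $A$ is principally polarized.

Let $C^\circ\subset C$ be the locus of good reduction. Put $\lambda=\det\mathcal L^\vee$, a line bundle of degree $h$. Let $G_b$ be the Hodge metric on $\Lambda_b$, and put $\mathcal E(b)=\mathcal E(\Lambda_b,G_b)$. Multiply the squared Hodge norm on $\lambda|_{C^\circ}$ by $e^{\mathcal E}$. In a local frame $\alpha$, the new metric has weight
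$$\psi=-\log\|\alpha\|^2-\mathcal E .$$

**Step 1: $\psi$ is subharmonic on $C^\circ$.** Fix $b_0\in C^\circ$ and take $W_0$ from Lemma 7. Extend a basis of $W_0$ to a symplectic basis. The nearby fibres are $\mathbf C^g/(\mathbf Z^g+\tau\mathbf Z^g)$, with $W_0=\mathbf Z^g$ and $\tau$ holomorphic.

Put $M=\operatorname{Im}\tau$. Then $G_b|_{W_0}=M^{-1}$, and $\alpha=dz_1\wedge\dots\wedge dz_g$ has $\|\alpha\|^2=\det M$. Near $b_0$ we have $G_b\ge\kappa G_{b_0}$, so Lemma 7 gives
$$\psi=\sup_{S\in\mathcal K(\mathbf Z^g)}\bigl(g+\log\det S-\operatorname{tr}(MS)\bigr).$$
This is a finite convex function of $M$, so it is continuous. It is a supremum of harmonic functions of $b$, so it is subharmonic.

**Step 2: the local setting at a bad point.** Let $t$ be a coordinate at $v$, and put $y=-\frac1{2\pi}\log|t|$. Write $T=T_v=T_s\exp N$, where $T_s$ has finite order $e$ and $N^2=0$. Put $V=\Lambda_{\mathbf Q}$. Choose a symplectic basis whose first half spans a Lagrangian $W_0\supset\Lambda\cap NV$.

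We use the standard description of the degeneration over the disc with coordinate $u$, where $u^e=t$ [FC, Ed].

* The period matrix is $\tau=\frac{\log t}{2\pi i}B+\tau_0(u)$. Here $\tau_0$ is holomorphic at $0$, and $B\ge0$ is the matrix of $N:V/W_{0,\mathbf Q}\to W_{0,\mathbf Q}$.
* The basis of $W_0$ is a frame of the Lie algebra $\mathcal L'$ of the Néron model over the $u$-disc. The bundle $\mathcal L$ is the sheaf of Galois-invariant sections of $\mathcal L'$.
* So $\mathcal L$ has a frame $u^{ea_k}\varepsilon_k$, where $(\varepsilon_k)$ is an eigenframe of $\mathcal L'$ and $0\le a_k<1$. The eigenvalues of $T$ are $\exp(\pm2\pi ia_k)$, $1\le k\le g$.

Put $c=\sum a_k$. A frame $\alpha$ of $\lambda$ at $v$ satisfies $\|\alpha\|^2\asymp|t|^{-2c}\det M$.

Fix a large $y_0$. The matrix $M-(y-y_0)B$ is harmonic on the closed $u$-disc $\{y\ge y_0\}$, including its centre. It is positive definite on the boundary, hence everywhere. So $\det M$ is bounded away from zero, and
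$$M\ge(y-y_0)B. \tag{3}$$

Write $V=V_1\oplus V'$, where $V_1$ is the generalized $1$-eigenspace of $T$ and $V'$ is its invariant complement. The two summands are symplectically orthogonal. Put
$$N_1=N\circ\mathrm{pr}_{V_1},\qquad W=\Lambda\cap NV_1,\qquad n=\operatorname{rank}W,\qquad \iota=[W:N_1\Lambda].$$
Here $\iota$ is a generalized index, namely the covolume of $N_1\Lambda$ divided by that of $W$. We have $f_v=\dim V'+n$. If $n=0$, read $\iota=1$ and $n\iota^{1/n}=0$.

**Step 3: the curvature mass at $v$.** Define a positive definite form $\beta$ on $NV$ by $\beta(Nx,Nx')=\bar x^{\mathsf T}B\bar x'$, where the bar denotes the class modulo $W_0$. Up to a fixed sign this equals the symplectic pairing $\langle x,Nx'\rangle$.

Thus $\beta(N_1x,w)=\pm\langle x,w\rangle$ for $w\in W$. As $\Lambda$ is unimodular and $W$ is primitive, $N_1\Lambda$ is the $\beta$-dual lattice of $W$. Hence $\det_\beta W=\iota^{-1}$.

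By (3), $BM^{-1}B\le B/(y-y_0)$. This says that $G\le\beta/(y-y_0)$ on $NV$. So $\det_GW\le\iota^{-1}(y-y_0)^{-n}$, and Lemma 6 gives
$$\mathcal E\ge\mathcal E(W,G)\ge\kappa\,n\iota^{1/n}\,y-O(\log y).$$
The function $\psi$ is bounded above near $v$, since $\mathcal E\ge0$ and $c\ge0$. So it extends subharmonically across $v$. Moreover,
$$\psi\le\Bigl(c+\frac{\kappa\,n\iota^{1/n}}{4\pi}\Bigr)\log|t|^2+O(\log y).$$

The curvature $\frac i{2\pi}\partial\bar\partial\psi$ is therefore a positive measure on $C$ of total mass $h$. Its mass at $v$ is at least the coefficient of $\log|t|^2$ above. Summing over $v$ and letting $\kappa\to1$, we obtain
$$4\pi h\ge\sum_v\bigl(4\pi c_v+n_v\iota_v^{1/n_v}\bigr). \tag{4}$$

**Step 4: comparison with the component group.** Put $\Delta=|\det(T-1\mid V')|$. We claim that $|\Phi_v|\le\iota\Delta$.

Put $\Lambda_1=\Lambda\cap V_1$ and $\Lambda_2=\Lambda\cap(T-1)V$. Then $\Phi_v=\Lambda_2/(T-1)\Lambda$, and $(T-1)V=W_{\mathbf Q}\oplus V'$. Intersect both lattices with $W_{\mathbf Q}$, and project both to $V'$ by $\mathrm{pr}'$. This gives
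$$|\Phi_v|=[W:N\Lambda_1]\cdot[\mathrm{pr}'\Lambda_2:(T-1)\mathrm{pr}'\Lambda]
=\iota\,[N_1\Lambda:N\Lambda_1]\cdot\frac{\Delta}{[\Lambda:\Lambda_1+\Lambda_2]} .$$
Since $N_1$ kills $\Lambda_2$, it maps $\Lambda/(\Lambda_1+\Lambda_2)$ onto $N_1\Lambda/N\Lambda_1$. This proves the claim.

Finally, $|1-\exp(\pm2\pi ia)|\le2\pi a$ for $a\ge0$. So $4\pi c\ge\sum_\zeta|1-\zeta|$, where $\zeta$ runs over the eigenvalues of $T$ on $V'$. The inequality of arithmetic and geometric means, applied to $f_v$ numbers, gives
$$4\pi c+n\iota^{1/n}\ge\sum_\zeta|1-\zeta|+n\iota^{1/n}\ge f_v(\Delta\iota)^{1/f_v}\ge f_v|\Phi_v|^{1/f_v}.$$
Together with (4), this proves Theorem 4. ∎

## 4. Proof of Theorem 5

We use reduction modulo $p$ as in [MM]. The idea of breaking off $n$ rational curves from an $n$-dimensional family with $n$ fixed points, which gives the constant $m+1$, is due to Jovanovic–Lehmann–Riedl [JLR]. The new point is the control of ramification in Step 4.

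Embed $Z\subset\mathbf P^N$, with hyperplane class $H$. Put
$$d=-K_Z\cdot\gamma,\qquad\vartheta=(m+1)\frac{\mathfrak f\cdot\gamma}{d},\qquad\eta=(m+1)\frac{H\cdot\gamma}{d}.$$
Choose $\epsilon>0$ with $\vartheta+\epsilon\eta<\lfloor\vartheta\rfloor+1$, and put $d_0=(\lfloor\vartheta\rfloor+1)/\epsilon$. Call $\nu:\mathbf P^1\to Z$ *admissible* if it meets $U$ and $0<H\cdot\nu\le d_0$.

**Step 1: passage to a finite group.** A local monodromy of $\nu^*\Lambda$ is conjugate to $\prod T_i^{\mu_i}$. Here the $T_i$ are commuting monodromies attached to one of the finitely many strata of $D$, and the $\mu_i$ are the contact orders. For admissible $\nu$ the $\mu_i$ are bounded, so only finitely many conjugacy classes occur.

Choose a prime $\ell$ such that reduction modulo $\ell$ preserves $\operatorname{rank}(T-1)$ for every $T$ in these classes. Let $\Pi$ be the monodromy group of $\Lambda/\ell\Lambda$. It is finite, and we have a $\Pi$-torsor over $U$.

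For $\sigma\in\Pi$, put $w(\sigma)=\operatorname{rank}_{\mathbf F_\ell}(\sigma-1)$. This depends only on the conjugacy class of the subgroup $\langle\sigma\rangle$, and
$$w(\sigma\sigma')\le w(\sigma)+w(\sigma'). \tag{5}$$
Put $w(\nu)=\sum_{y\in\mathbf A^1}w(I_y)$, where $I_y$ is the inertia group at $y$ of the pulled-back torsor. We must find admissible maps with $w(\nu)\le\vartheta$.

**Step 2: reduction to characteristic $p$.** In a family of admissible maps over a noetherian base on which $|\Pi|$ is invertible, $w(\nu)$ is a constructible function. Indeed, over an integral base, after shrinking and a finite base change, the set $\nu^{-1}(D)\cup\{\infty\}$ is a disjoint union of sections. By Abhyankar's lemma [SGA1, XIII, §5], the inertia along each section is constant up to conjugacy. Noetherian induction gives constructibility.

So the points of $\Gamma$ whose image lies on an admissible $\nu$ with $w(\nu)\le\vartheta$ form a constructible set. It suffices to show that this set meets any given nonempty open $\Gamma^\circ\subset\gamma^{-1}(U)$.

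Spread out all the data over a finitely generated subring of $\mathbf C$ in which $|\Pi|$ is invertible. We may assume that $Z$, $\Gamma$ and the $D_i$ are smooth with geometrically connected fibres, and that $D$ has relative normal crossings. Admissible maps form a scheme of finite type. By constructibility and Chevalley's theorem, it suffices to find the required $\nu$ over the algebraic closure $k$ of the residue field at each closed point. We now work over $k$, of characteristic $p\nmid|\Pi|$.

**Step 3: breaking.** Let $q$ be the genus of $\Gamma$. Precompose $\gamma$ with a $k$-linear Frobenius map of large degree $Q$. This gives $\gamma':\Gamma'\to Z$, where $\Gamma'$ has genus $q$. Put
$$n=\lfloor Qd/(m+1)\rfloor-q.$$
Choose distinct points $p_1,\dots,p_n\in\Gamma'$ over $\Gamma^\circ$. Put $z_j=\gamma'(p_j)$ and $L=\gamma'^*\mathcal O(H)$.

The scheme $\operatorname{Mor}(\Gamma',Z)$ has dimension at least $Qd-mq$ at $\gamma'$ [Ko, II.1]. Impose the conditions that $p_j\mapsto z_j$ for all $j$, and that $\mathcal O(H)$ pulls back to $L$. This leaves an irreducible family $\mathcal B\ni\gamma'$ with
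$$\dim\mathcal B\ge Qd-mq-mn-q\ge n .$$

Regard $\mathcal B$ as a locally closed subset of the projective space of tuples $s\in H^0(\Gamma',L)^{N+1}$. On its closure $\overline{\mathcal B}$, the vector $s(p_j)$ stays on the line defined by $z_j$. So the condition $s(p_j)=0$ is cut out on $\overline{\mathcal B}$ by a single hyperplane. Hence some $s^0\in\overline{\mathcal B}$ vanishes at all of $p_1,\dots,p_n$.

Choose an arc $\operatorname{Spec}R\to\overline{\mathcal B}$, with $R=k[[t]]$, whose closed point is $s^0$ and whose generic point lies in $\mathcal B$. It gives a rational map $\Gamma'_R\dashrightarrow Z$. This map is undefined at each $(p_j,0)$, since that point is an isolated base point of the tuple on a regular surface. The same holds after any finite extension of $R$.

On the generic fibre, mark the points that map to $D$. We apply properness of the space of twisted stable maps to the tame stack $\Gamma'\times Z\times B\Pi$ [AV, Theorem 1.4.1]. After a finite extension of $R$, we get a pointed nodal model $\mathcal C\to\Gamma'_R$ with the following properties.

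* The map to $Z$ extends to $\mathcal C$.
* The torsor extends away from the nodes and the marked sections.
* The inertia along each marked section is constant up to conjugacy.
* At each node, the two branches have conjugate inertia groups.

The fibre $\Theta_j$ of $\mathcal C$ over $(p_j,0)$ is a tree of smooth rational curves, attached to $\Gamma'$ at one point. It is not contracted in $Z$, because the rational map is undefined at $(p_j,0)$. Its image is connected, and contains $z_j$ because the section $p_j$ maps to $z_j$.

So some component $E_j\subset\Theta_j$ maps onto a curve through $z_j\in U$. Identify $E_j$ with $\mathbf P^1$ so that $\infty$ is the node leading towards $\Gamma'$. Let $\nu_j:\mathbf P^1\to Z$ be the resulting map. Since $\mathcal C$ is normal, the extended torsor agrees with the pullback from $U$ at the generic point of $E_j$.

**Step 4: counting ramification.** Let $w_j$ be the sum of $w(I_b)$ over the marked points $b\in\Theta_j$.

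Consider any component of $\Theta_j$. By Grothendieck's description of the tame fundamental group of a punctured line [SGA1, XIII, 2.12], there are inertia generators at its special points whose product is $1$. By (5), the value of $w$ at the node leading towards $\Gamma'$ is at most the sum of its values at the other special points.

By induction from the leaves of the tree, the value of $w$ at any node is at most the sum over the marked points lying beyond that node. Applying this to the points of $E_j\setminus\{\infty\}$ gives $w(\nu_j)\le w_j$.

On the generic fibre, a point with contact orders $\mu_i$ along the $D_i$ has $w\le\sum\mu_if_i$, by Abhyankar's lemma and (5). Therefore $\sum_jw_j\le Q\,\mathfrak f\cdot\gamma$. Also $\sum_jH\cdot\nu_j\le Q\,H\cdot\gamma$. So for some $j$,
$$w(\nu_j)+\epsilon\,H\cdot\nu_j\le\frac Qn\,(\mathfrak f\cdot\gamma+\epsilon\,H\cdot\gamma).$$
As $Q\to\infty$, the right side tends to $\vartheta+\epsilon\eta<\lfloor\vartheta\rfloor+1$. For large $Q$, the map $\nu_j$ is therefore admissible, and the integer $w(\nu_j)$ is at most $\vartheta$. ∎

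## 5. Restriction to curves and proof of Theorem 2

We first recall the standard Hodge-theoretic bound over a curve $C$ of genus $q$:
$$r\le f-2h+2g(q-1)+2g_0. \tag{6}$$
Let $j:C^\circ\to C$ be the inclusion. By Zucker [Zu], $H^i(C,j_*\Lambda_{\mathbf Q})$ is a pure Hodge structure whose extreme Hodge piece is $H^i(C,\mathcal L)$. Sections modulo trace and torsion embed in the Hodge classes of $H^1$. The Euler characteristic formula and Riemann–Roch give
$$\dim H^1(C,j_*\Lambda_{\mathbf Q})=f+4g(q-1)+4g_0,\qquad h^1(\mathcal L)=h+g(q-1)+g_0 .$$
Subtracting twice the second number from the first gives (6).

From now on, $Z$ denotes a smooth projective model of the function field over which $A$ is defined. We choose an open set $U\subset Z$, with simple normal crossing complement $D$, over which $A$ extends to an abelian scheme $\mathcal A$. For a curve $\nu:C\to Z$ meeting $U$, write $A_\nu$ for the pullback. An abelian variety is *constant* if it equals its trace. A simple abelian variety is either constant or has trace zero.

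**Lemma 8.** *Let $A$ be simple with trace zero. If $\nu:C\to Z$ passes through a very general point and $A_\nu$ is not constant, then $r(A)\le r(A_\nu)$.*

*Proof.* Since $A$ is simple, the multiples of any non-torsion section $s$ are Zariski dense in $A$. The family and all its sections are defined over a countable algebraically closed subfield of $\mathbf C$. Let $z\in\nu(C)$ be generic over that field. Then the multiples of $s(z)$ are dense in $\mathcal A_z$, for every non-torsion $s$.

The trace of $A_\nu$ specializes to a proper abelian subvariety of $\mathcal A_z$. So no non-torsion section restricts into the trace. ∎

**Lemma 9.** *In Lemma 8, let $C=\mathbf P^1$ and put $F=\sum_{y\in\mathbf A^1}f_y(A_\nu)$. Then $r(A)<(1-\frac1{2\pi})F$. If $g=1$ and $F\le12n$ for an integer $n$, then $r(A)\le10n-2$.*

*Proof.* Let $g'=g-\dim\operatorname{Tr}A_\nu\ge1$, and let $f,h$ be the invariants of $A_\nu$. The point $\infty$ contributes at most $2g'$ to the conductor, so $f\le F+2g'$. Lemma 8, inequality (6) and Theorem 4 give
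$$r(A)\le f-2h-2g'\le\Bigl(1-\frac1{2\pi}\Bigr)(F+2g')-2g'<\Bigl(1-\frac1{2\pi}\Bigr)F .$$

For $g=1$, Noether's formula gives $f\le12h$. If $h\le n$, then $r(A)\le10h-2\le10n-2$. If $h\ge n+1$, then $r(A)\le(12n+2)-2(n+1)-2=10n-2$. ∎

We also use the Lefschetz theorem [GM]. If $\Gamma$ is a general complete intersection curve in a normal projective variety, and $U$ is a given smooth open subset, then $\pi_1(\Gamma\cap U)\to\pi_1(U)$ is surjective.

**Proof of Theorem 2.** Take for $Z$ a resolution of $Y$. The curve $\Gamma$ lifts to $\gamma:\Gamma\to Z$, transverse to $D$, with $K_Z\cdot\gamma=K_Y\cdot\Gamma$.

(a) By the Lefschetz theorem, restriction to $\Gamma$ preserves the monodromy invariants. So it preserves the dimension of the trace of each simple factor of $A$.

For a factor with trace zero, the rank does not drop on restriction, by Lemma 8. For a constant factor $B$ the rank is that of $\operatorname{Hom}(\operatorname{Alb}Z,B)$. It does not drop either, since $\operatorname{Jac}\Gamma\to\operatorname{Alb}Z$ is onto. Hence $r\le r(A_\Gamma)$. Now combine (6) with Theorem 4.

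(b) Transversality and Theorem 4 give $\mathfrak f\cdot\gamma=f(A_\Gamma)\le4\pi h$. By Theorem 5, there is a rational curve $\nu$ through a very general point $z$ with
$$F\le4\pi(m+1)\frac{h}{-K_Y\cdot\Gamma}.$$
If $A_\nu$ were constant, every point of $\mathcal A_z$ would lie on a rational curve, and $X$ would be uniruled. So $A_\nu$ is not constant. In particular $A$ has trace zero, and Lemma 9 applies. ∎

## 6. Proofs of Theorem 1 and Corollary 3

Replace $X$ by a birational model that carries one of the following families of *test curves* $\Gamma\to X_{\rm reg}$.

* **Case I.** $X$ is klt with $-K_X$ nef, and $\Gamma$ is a general complete intersection of sufficiently ample divisors. Then $T_X|_\Gamma$ is nef, by Ou's generic nefness theorem [Ou] applied on a small $\mathbf Q$-factorialization.
* **Case II.** $X$ is smooth and rationally connected, and $\Gamma$ is a general deformation of a very free rational curve. Then $T_X|_\Gamma$ is ample [Ko, II.3, IV.3].

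In both cases the test curves cover $X$. A general one avoids any given subset of codimension two and is transverse to any given reduced divisor. For a dominant rational map $p:X\dashrightarrow Z$, write $\gamma=p|_\Gamma$.

**Lemma 10.** *Let $\Psi:X\dashrightarrow\mathcal A$ be dominant, and let $p:X\dashrightarrow Z$ be the induced map. Assume that no prime divisor of $X$ is mapped into a subset of codimension two in $Z$. Put $c_1=12$, and $c_g=\max(4\pi,4g)$ for $g\ge2$. For a general test curve,*
$$h(A_\gamma)\le-K_Z\cdot\gamma\qquad\text{and}\qquad\mathfrak f\cdot\gamma\le c_g\,(-K_Z\cdot\gamma).$$

*Proof.* Let $x\in\Gamma$. If $p$ is smooth at $x$, put $\mu_x=1$. Otherwise $x$ is a general point of a divisor that dominates a divisor of $Z$. In étale coordinates $p$ then has the form $(x_1^{\mu_x},x_2,\dots,x_{\dim Z})$, and $\Gamma$ is transverse to $\{x_1=0\}$.

Let $\mathcal F$ be the kernel of $dp:T_X|_\Gamma\to\gamma^*T_Z$. The cokernel of $dp$ has length $\mu_x-1$ at $x$. So
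$$\deg(T_X|_\Gamma/\mathcal F)=-K_Z\cdot\gamma-\sum_x(\mu_x-1).$$

The differential of $\Psi$ gives a generically surjective rational map from $\mathcal F$ to the Lie algebra bundle $\mathcal L$ of $A_\gamma$. We claim that it is regular.

Étale locally at $x$, the map $p$ factors through the smooth map $p'=(x_1,\dots,x_{\dim Z})$, and $\mathcal F=\ker dp'|_\Gamma$. Base-change $p'$ along $p'|_\Gamma$. This gives a scheme smooth over the germ of $\Gamma$, with a tautological section whose normal bundle is $\mathcal F$.

On the component containing this section, $\Psi$ induces a rational map from the generic fibre to $A_\gamma$. By Weil's extension theorem and the Néron mapping property [BLR], it extends to a morphism to the Néron model. Differentiating along the section proves the claim.

Let $\mathcal G$ be the kernel of $\mathcal F\to\mathcal L$. Then $\deg(\mathcal F/\mathcal G)\le-h(A_\gamma)$. The quotient $T_X|_\Gamma/\mathcal G$ of a nef bundle has nonnegative degree. Hence
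$$h(A_\gamma)+\sum_x(\mu_x-1)\le-K_Z\cdot\gamma. \tag{7}$$

If $\gamma(x)\in D$, then $\gamma(x)$ lies on a single $D_i$, with contact order $\mu_x$. It contributes $\mu_xf_i$ to $\mathfrak f\cdot\gamma$. If $\mu_x=1$, this equals $f_x(A_\gamma)$. If $\mu_x\ge2$, it is at most $2g\mu_x\le4g(\mu_x-1)$. Thus
$$\mathfrak f\cdot\gamma\le f(A_\gamma)+4g\sum_x(\mu_x-1).$$
Now use (7) together with $f\le4\pi h$, or with $f\le12h$ when $g=1$. ∎

**Lemma 11.** *In Case I, let $p:X\dashrightarrow Z$ be dominant, and let $A$ be simple over $\mathbf C(Z)$. If $h(A_\gamma)=0$ for a general test curve, then $r(A)\le2\dim Z$.*

*Proof.* By Theorem 4, all local monodromies of $A_\gamma$ are trivial. As $h=0$, the Hodge metric on $\lambda$ is flat, so the period map is constant. The monodromy on $\Gamma$ therefore preserves the Hodge metric, and is finite.

Let $X^\circ\subset X_{\rm reg}$ be the open set on which $p$ is defined and maps into $U$. The image of $\pi_1(X^\circ)$ has finite index in $\pi_1(U)$. By the Lefschetz theorem, $\Lambda$ has finite monodromy group $\Pi$ on $U$. On the corresponding cover $\widetilde U$, the family is constant by the theorem of the fixed part. Call its fibre $B$. Let $\widetilde Z$ be a smooth equivariant projective compactification of $\widetilde U$.

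We claim that $h^0(\Omega^1_{\widetilde Z})\le\dim Z$. The curve $\Gamma$ meets every prime divisor in $X\setminus X^\circ$ transversally. So the pullback of $\widetilde U\to U$ to $X^\circ$ is unramified along these divisors. By purity, a connected component of it extends to a finite étale cover $\widetilde X\to X_{\rm reg}$.

By the Lefschetz theorem, the preimage $\widetilde\Gamma$ of $\Gamma$ is connected, and the image of its fundamental group has finite index in $\pi_1(\widetilde Z)$. Hence the pullback
$$H^0(\Omega^1_{\widetilde Z})\to H^0(\widetilde\Gamma,\Omega^1_{\widetilde X}|_{\widetilde\Gamma})$$
is injective. A nonzero section of the dual of a nef bundle on a curve vanishes nowhere. So $H^0(\Omega^1_{\widetilde Z})$ injects into a single cotangent space of $\widetilde Z$. This proves the claim.

Sections of $A$ are the $\Pi$-equivariant maps $\widetilde Z\to B$. Hence $r(A)\le\operatorname{rank}\operatorname{Hom}_\Pi(\operatorname{Alb}\widetilde Z,B)$.

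As $A$ is simple, $B$ is simple as an abelian variety with $\Pi$-action. So $\operatorname{End}_\Pi(B)_{\mathbf Q}$ is a division algebra acting on $H_1(B,\mathbf Q)$, and has dimension at most $2g$. By the claim, $B$ occurs in $\operatorname{Alb}\widetilde Z$ with multiplicity at most $\dim Z/g$. Thus $r(A)\le2\dim Z$. ∎

**Proof of Theorem 1.** The rank $r$ is an isogeny invariant and is additive in products. The variety $X$ dominates the total space of each simple factor of $A$. So it suffices to treat a simple $A/K$ of dimension $g$ whose total space is dominated by $X$, and to prove
$$r\le10m+8\quad\text{if }g=1,\qquad r<(2\pi-1)g(m+1)\quad\text{if }g\ge2. \tag{8}$$
Indeed, $(2\pi-1)(m+1)<10m+8$.

Suppose first that $A$ is constant. In Case I, Lemma 11 gives $r\le2m$. In Case II the base is rationally connected, so $r=0$. We may therefore assume that $A$ has trace zero and $r\ge1$.

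*Descent to the field of moduli.* Choose a polarization $\theta$ and independent sections $s_1,\dots,s_r$. The multiples of $s_1$ are Zariski dense, so the tuple $(A,\theta,s_1,\dots,s_r)$ has no nontrivial geometric automorphism. It therefore defines a $K$-point of the fine moduli space $\mathcal M$ of automorphism-free tuples.

Let $K_0\subset K$ be the residue field of its image in $\mathcal M$. The tuple descends to $K_0$. The descended abelian variety is simple, with trace zero and rank $r$. We replace $A$ by it.

Choose $Z$, $U$ and $\mathcal A$ for $K_0$, with $U\to\mathcal M$ injective. Then $1\le\dim Z\le m$, and $X$ dominates $\mathcal A$.

Only finitely many prime divisors of $X$ map into subsets of codimension two in $Z$. Their valuations restrict to divisorial valuations of $K_0$. After blowing up $Z$ to extract these, and shrinking $U$, the hypothesis of Lemma 10 holds. Choose a very general test curve.

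*The case $K_Z\cdot\gamma\ge0$.* This cannot happen in Case II, where an ample bundle maps generically onto $\gamma^*T_Z$. In Case I, Lemma 10 gives $h(A_\gamma)=0$, and Lemma 11 gives $r\le2m$.

*The case $K_Z\cdot\gamma<0$.* By Lemma 10 and Theorem 5, there is a nonconstant $\nu:\mathbf P^1\to Z$ through a very general point with
$$F=\sum_{y\in\mathbf A^1}f_y(A_\nu)\le c_g\,(m+1).$$

Suppose that $A_\nu$ were constant. Its polarization would then be constant. So would its sections, since every map from $\mathbf P^1$ to an abelian variety is constant. Then $U\to\mathcal M$ would contract the image of $\nu$, contrary to injectivity. So $A_\nu$ is not constant, and Lemma 9 applies.

For $g=1$ we have $F\le12(m+1)$, so $r\le10(m+1)-2$. For $g\ge2$ we have $c_g\le2\pi g$, so
$$r<\Bigl(1-\frac1{2\pi}\Bigr)\,2\pi g\,(m+1)=(2\pi-1)g(m+1).$$
This proves (8). ∎

**Proof of Corollary 3.** Here $X$ is the given smooth total space, and $\Gamma\subset Y_{\rm reg}$ is as in Theorem 2. The zero section $\sigma$ is a morphism near $\Gamma$. Since $d\varphi\circ d\sigma=\mathrm{id}$, the map $\varphi$ is smooth along $\sigma(\Gamma)$.

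The Néron mapping property gives a generically bijective map $\sigma^*T_{X/Y}|_\Gamma\to\mathcal L$. Taking degrees,
$$h\le K_X\cdot\sigma(\Gamma)-K_Y\cdot\Gamma\le-K_Y\cdot\Gamma .$$
For $Y=\mathbf P^m$, take $\Gamma$ to be a line and apply Theorem 2(a).

Now let $K_X\equiv0$ and let $A$ be simple. Then $X$ is not uniruled. Take $\Gamma$ cut out by sufficiently ample divisors. If $K_Y\cdot\Gamma<0$, apply Theorem 2(b).

Otherwise $h=0$ and $K_Y\cdot\Gamma=0$. By Ambro's canonical bundle formula [Am], there is a klt pair $(Y,\Delta_Y)$ with $K_Y+\Delta_Y\sim_{\mathbf Q}0$. Since $\Delta_Y\cdot\Gamma=0$, we have $\Delta_Y=0$. So $Y$ itself falls under Case I. Lemma 11, applied with $Y$ in place of $X$, gives $r\le2m$. ∎
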